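\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\def\real{\mathbb{R}}
\def\Crit{\mathrm{Crit}}
\def\id{\mathrm{id}}
\def\JJ{\mathcal{J}}
\def\KK{\mathcal{K}}
\def\LL{\mathcal{L}}
\def\PP{\mathcal{P}}
\def\QQ{\mathcal{Q}}
\def\RR{\mathcal{R}}
\def\WW{\mathcal{W}}

\begin{document}
\title{On the susceptibility function of Collet--Eckmann interval maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_t$ be a smooth family of topologically conjugate interval maps with nonflat critical points. Assume that $f_0$ is topologically exact and Collet--Eckmann or, more generally, has exponential shrinking of components. We prove that the average $\RR(t)$ of a $C^k$ observable with respect to the SRB measure of $f_t$ is a $C^k$ function of $t$, for every $k\ge1$. No assumption is made on the recurrence of the critical points, on their number or orders, or on the Schwarzian derivative. We obtain $\RR'(0)$ by an explicit summation of the possibly divergent series $\Psi(1)$, where $\Psi$ is the susceptibility function. This proves the remaining, smooth, case of Baladi's Conjecture~A. The same summation applies in the piecewise expanding case.
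\end{abstract}
\maketitle

\section{Introduction and main results}

Consider a family $f_t$ of interval maps, each with an SRB measure $\mu_t$. By this we mean an invariant probability measure which gives the time averages of continuous functions along Lebesgue almost every orbit. For an observable $\varphi$, put $\RR(t)=\int\varphi\,d\mu_t$. The linear response problem asks whether $\RR$ is differentiable, and what its derivative is. Write $f=f_0$. If $\partial_tf_t|_{t=0}=X\circ f$ and $\mu_0=\rho_0\,dx$, Ruelle's candidate for $\RR'(0)$ is the value at $z=1$ of the susceptibility function
\begin{equation}\label{psi}
\Psi(z)=\sum_{j=0}^\infty z^j\int X(y)\,\rho_0(y)\,(\varphi\circ f^j)'(y)\,dy\,.
\end{equation}
For uniformly hyperbolic attractors, the analogous series converges and gives the derivative \cite{Ru1}. If $f$ has a critical point, the radius of convergence can be smaller than $1$ \cite{Ru2}.

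Baladi \cite{Ba} studied $\Psi$ for piecewise expanding unimodal maps. She showed that $\RR$ need not be Lipschitz and, when a certain weighted total jump vanishes, she attached a number $\Psi_1$ to the series $\Psi(1)$. Her Conjecture~A concerns a mixing unimodal map $f$ which is either piecewise expanding with nonperiodic critical point, or smooth and Collet--Eckmann with nonflat critical point. It predicts that $\RR$ is differentiable, with $\RR'(0)=\Psi(1)$ in a suitable sense, as soon as all the $f_t$ are topologically conjugate to $f$.

The piecewise expanding case was proved by Baladi and Smania \cite{BS1}, with $\RR'(0)=\Psi_1$ (see \cite{BMS} for the boundary behaviour of $\Psi$). In the smooth case, differentiability has been obtained under additional hypotheses. Ruelle \cite{Ru3} treated analytic Misiurewicz maps, and Baladi and Smania \cite{BS2} treated holomorphic families of quadratic-like maps. The result closest to ours is \cite{BS3}. It gives one derivative for symmetric unimodal maps with negative Schwarzian derivative and a quadratic critical point which is \emph{topologically slowly recurrent}. The introduction of \cite{BS3} asks whether slow recurrence can be replaced by the Collet--Eckmann condition, and whether the derivative is a resummation of $\Psi(1)$. For transversal families, linear response can fail \cite{BBS}.

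\smallskip

We answer both questions. Let $\LL$ be the Perron--Frobenius operator of $f$, let $\psi$ be a smooth probability density, and set
\begin{equation}\label{sum}
\Psi^{[n]}=\sum_{j=0}^{n-1}\int X(y)\,(\LL^{n-j}\psi)(y)\,(\varphi\circ f^j)'(y)\,dy\,.
\end{equation}
In our setting $\LL^m\psi\to\rho_0$ in $L^1$, so that the $j$th term tends to the $j$th coefficient of $\Psi$ as $n\to\infty$. We interpret $\Psi(1)$ as $\lim_n\Psi^{[n]}$. Sums of this form occur in the formal argument of \cite[Appendix B]{Ba}. As usual, a smooth map is called Collet--Eckmann if all its periodic points are hyperbolic repelling and $\liminf\frac1n\log|(f^n)'(f(c))|>0$ for each critical point $c$.

\begin{theoremA}
Let $f$ be a $C^\infty$ Collet--Eckmann unimodal map with a nonflat maximum at $c$, topologically mixing on $I=[f^2(c),f(c)]$. Let $f_t=f+X_t\circ f$ be topologically conjugate to $f$ for all small $t$, where $X_t(x)$ is $C^\infty$ in $(t,x)$ and $X_0=0$. Put $X=\partial_tX_t|_{t=0}$. If $\varphi$ is $C^k$, with $1\le k\le\infty$, then $\RR$ is $C^k$ near $0$. Moreover
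$$\RR'(0)=\lim_{n\to\infty}\Psi^{[n]}\,,$$
exponentially fast, for every smooth probability density $\psi$ supported in the interior of $I$.
\end{theoremA}

This is a special case of Theorem~\ref{main}, which allows several critical points and finite smoothness. For smooth topologically exact maps, the expansion hypothesis of that theorem is equivalent to the existence of an exponentially mixing absolutely continuous invariant probability measure \cite{RL}. We also show (Proposition~\ref{pw}) that $\Psi^{[n]}\to\Psi_1$ in the piecewise expanding case. Together with \cite{BS1}, this gives both cases of Conjecture~A, with a single interpretation of $\Psi(1)$.

The summation \eqref{sum} uses more than the coefficients of $\Psi$, and we make no claim about Abel limits. We also leave open the case of subexponential growth along the critical orbits, which is raised in \cite{BS3} as well.

\smallskip

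The proof does not differentiate a transfer operator. Let $h_t$ be the conjugacy. In Section~\ref{two} we show that intervals shrink exponentially under pull-back, uniformly in $t$. This is a uniform version of an argument of Nowicki and Przytycki \cite{NP} (see \cite[Appendix A]{BS2} for a related statement). The main step is in Section~\ref{three}, where we bound all $t$-derivatives of $\log|h_t(W)|$ for intervals $W$. The estimate is a contraction argument, with weights given by the time that an interval needs to cover the phase space. It replaces the slow recurrence assumption. In Section~\ref{four} we prove uniform exponential convergence to $\mu_t$. In Section~\ref{five} we pull the measures back by $h_t$, as is classical in hyperbolic dynamics \cite{KKPW}, and interpolate between the two estimates. Section~\ref{six} deals with piecewise expanding maps.

\section{Setting and uniform shrinking of intervals}\label{two}

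Let $r\in\{2,3,\dots,\infty\}$. We consider maps $f_t:I_t\to I_t$ of compact intervals, for $|t|\le t_0$, and we write $f=f_0$, $I=I_0$. We assume:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The endpoints of $I_t$ are $C^r$ in $t$. On a neighbourhood of $\bigcup_t\{t\}\times I_t$, the map $f_t(x)$ is $C^r$ in $(t,x)$ and
$$f_t'(x)=w(t,x)\prod_{c\in\Crit}(x-c(t))^{\ell_c-1}\,.$$
Here $\Crit$ is a set of $q\ge1$ points, the $\ell_c\ge2$ are integers, the $c(t)$ are distinct interior points of $I_t$ with $c(0)=c$, the functions $c(t)$ and $w$ are $C^r$, and $w$ does not vanish.
\item There are increasing homeomorphisms $h_t:I\to I_t$ with $h_0=\id$, $h_t\circ f=f_t\circ h_t$, and $h_t(c)=c(t)$ for $c\in\Crit$.
\item The map $f$ is topologically exact (every interval is mapped onto $I$ by some iterate) and has \emph{exponential shrinking of components}: there are $\delta_0>0$ and $\xi<1$ such that, for every interval $J$ with $|J|\le\delta_0$ and every $n\ge1$, the components of $f^{-n}(J)$ have length at most $\xi^n$.
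\end{enumerate}
For a probability density $\psi$, define the finite-time averages
$$\RR_n(t)=\int\varphi(f_t^n(x))\,\psi(x)\,dx\,.$$

\begin{theorem}\label{main}
Assume (i)--(iii). If $t_0$ is small enough, each $f_t$ has a unique absolutely continuous invariant probability measure $\mu_t$, which is mixing and is the SRB measure. Let $1\le k<r$ be an integer, and let $\psi$ be a $C^r$ probability density supported in the interior of every $I_t$. There are $C$ and $\theta<1$ such that, for every $C^k$ function $\varphi$, the function $\RR$ is $C^k$ and
$$\|\RR-\RR_n\|_{C^k([-t_0,t_0])}\le C\theta^n\|\varphi\|_{C^k}\,,\qquad\forall n\ge0\,.$$
If $\partial_tf_t|_{t=0}=X\circ f$, then $|\RR'(0)-\Psi^{[n]}|\le C\theta^n\|\varphi\|_{C^k}$.
\end{theorem}

\begin{proof}[Proof of Theorem A, assuming Theorem \ref{main}]
Take $I_t=[f_t^2(c),f_t(c)]$. Since $f_t'=(1+X_t'\circ f)f'$, condition (i) holds with $r=\infty$. A conjugacy fixes the turning point and sends $f^j(c)$ to $f_t^j(c)$, which gives (ii). By mixing, all high iterates of an interval contain $c$. They therefore contain $f(c)$ and $f^2(c)$, so $f|_I$ is exact. Finally, a topologically exact $C^\infty$ Collet--Eckmann map with nonflat critical points has exponential shrinking of components, by \cite[Corollary A]{RL} (see \cite{NS} for negative Schwarzian derivative).
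\end{proof}

We assume (i)--(iii) until the end of Section~\ref{five}. Constants are independent of $t$. We shall decrease $t_0$ finitely many times, in a way which does not depend on $k$.

Let $E$ be the union of the backward orbit of $\Crit$ and the forward orbit of $\Crit\cup\partial I$. This set is forward invariant, and it is dense by exactness. For $x\in E$, the function $t\mapsto h_t(x)$ is $C^r$. This is clear on the forward orbit. On the backward orbit it follows inductively from the implicit function theorem, because $h_t(x)$ is noncritical when $x$ is. Since each $h_t$ is monotone, $h_t\to\id$ uniformly as $t\to0$.

Unless stated otherwise, intervals are closed nondegenerate subintervals of $I$. For an interval $W$ we set
$$|W|_t=|h_t(W)|\,,\qquad T(W)=\min\{n\ge0: f^nW=I\}\,.$$
Enlarging $W$ does not increase $T(W)$, and $T(fW)=T(W)-1$ if $W\ne I$. Let $\Lambda\ge3$ be a bound for all $|f_t'|$. Then $|W|_t\ge C^{-1}\Lambda^{-T(W)}$. By (iii), there is $\beta_0>0$ with
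\begin{equation}\label{esc0}
|W|\le Ce^{-\beta_0T(W)}\,.
\end{equation}

We need two standard distortion estimates. Write $f_t'=w\,\Pi_t'$, where $\Pi_t$ is a polynomial, and let $\ell$ be its degree. Since $|fW|_t$ is comparable to $\int_{h_tW}|\Pi_t'|$, we have
\begin{equation}\label{remez}
\frac{|fW|_t}{|fJ|_t}\le C\Bigl(\frac{|W|_t}{|J|_t}\Bigr)^{\ell}\,,\qquad\forall J\subset W\,.
\end{equation}
Next, $\Pi_t$ has negative Schwarzian derivative, because all its critical points are real, and $\log|w|$ is Lipschitz. So on an interval $U$ without critical points, $f_t$ multiplies the cross-ratio $|U||J|/(|L||R|)$, where $L$ and $R$ are the components of $U\setminus J$, by at least $e^{-C|U|}$. This gives the following form of the Koebe principle \cite[Section IV.1]{dMvS}.

\begin{lemma}\label{koebe}
Let $J\subset U$, where $f^n$ has no critical point in the interior of $U$, and put $S=\sum_{j<n}|f^jU|_t$. Assume that both components of $f^nU\setminus f^nJ$ have $|\cdot|_t$-length at least $\sigma|f^nJ|_t$. Then both components of $U\setminus J$ have $|\cdot|_t$-length at least $e^{-CS}\sigma^2(1+2\sigma)^{-1}|J|_t$, and the distortion of $f_t^n$ on $h_tJ$ is at most $e^{CS}(1+1/\sigma)^2$.
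\end{lemma}

The main result of this section is that \eqref{esc0} holds uniformly.

\begin{proposition}\label{shrink}
If $t_0$ is small, there is $\beta\in(0,1)$ such that for all $t$ and $W$
\begin{equation}\label{esc}
C^{-1}\Lambda^{-T(W)}\le|W|_t\le Ce^{-\beta T(W)}\,.
\end{equation}
\end{proposition}

We shall also use two lemmas. The first is essentially due to Przytycki \cite{Pr}.

\begin{lemma}\label{return}
Let $\sigma$ be small, $c\in\Crit$ and $n\ge1$. If $y$ and $f_t^n(y)$ both lie within distance $\sigma$ of $c(t)$, then $n\ge\log(1/\sigma)/(4\log\Lambda)$.
\end{lemma}

\begin{lemma}\label{cont}
For every $\eta'>0$ there are $\eta\in(0,1]$ and $C_0$ such that, for all $t$ and all intervals $J\subset W$,
$$|J|_t\ge|W|_t^{1+\eta}\quad\Longrightarrow\quad T(J)\le(1+\eta')T(W)+C_0\,.$$
\end{lemma}

We first prove Proposition~\ref{shrink}.

\begin{proof}
Given $x\in I$ and a ball $B$ of $I$ centred at $f^mx$, the \emph{chain} of $B$ consists of the components $U^j\ni f^jx$ of $f^{-(m-j)}B$, for $0\le j\le m$. Its \emph{criticality} is the number of $j<m$ such that $U^j$ meets $\Crit$. We say that $J$ is \emph{$\sigma$-inside} $U$ if $h_tU$ contains all the points of $I_t$ within distance $\sigma|J|_t$ of $h_tJ$.

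\smallskip
\emph{Step 1.} We claim that for each $D$ there is $\sigma_D$ with the following property. Let $V^j\subset U^j$ be two chains along the same orbit. Assume that $(U^j)$ has criticality at most $D$, that $\sum_j|U^j|_t\le1$, and that each $|U^j|_t$ is smaller than a suitable constant. If $V^m$ is $\sigma_D$-inside $U^m$, then $|V^0|_t\le|U^0|_t/2$.

Call $j<m$ critical if $U^j$ meets $\Crit$, a boundary index if $U^j$ meets $\partial I$, and regular otherwise. The first two cases exclude each other, as $U^j$ is small. If $j$ is regular, $f$ maps $U^j$ diffeomorphically onto $U^{j+1}$. In that case $U^{j+1}$ misses $\partial I$, since an interior point which is mapped to $\partial I$ is critical. Hence $\{0,\dots,m-1\}$ splits into at most $3D+2$ blocks $\{j,\dots,j'-1\}$. Each block is a single critical index, a run of boundary indices, or a run of regular indices.

It suffices to show, for each block, that if $V^{j'}$ is $\sigma$-inside $U^{j'}$ then $V^j$ is $\sigma'$-inside $U^j$, where $\sigma'\to\infty$ as $\sigma\to\infty$. For regular runs this is Lemma~\ref{koebe}. In the other two cases, if $V^j\subset W\subset U^j$, the ratio $|f^{j'-j}W|_t/|f^{j'-j}V^j|_t$ is bounded in terms of $|W|_t/|V^j|_t$. For a critical index this is \eqref{remez}. Along a boundary run the distortion is bounded, because the intervals stay away from $\Crit$ and have total length at most $1$. Since $f^{j'-j}$ maps the boundary of $U^j$ relative to $I$ into that of $U^{j'}$, the claim follows.

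\smallskip
\emph{Step 2.} Let $T(W)=n$ and $x\in W$. Put $R_j=\min_{c\in\Crit}\max_{y\in f^jW}|y-c|$. We have $|f^{j+1}W|\le CR_j|f^jW|$ and $|f^nW|\ge|W|$, so that
\begin{equation}\label{rec}
\sum_{j<n}\log(1/R_j)\le Cn\,.
\end{equation}
Let $K>1$ and a small $\delta$ be given. Let $(U_m^j)_j$ and $(V_m^j)_j$ be the chains of the balls of radii $\delta$ and $\delta/K$ centred at $f^mx$. Since $T(U_m^j)\ge m-j+T(U_m^m)$, the bound \eqref{esc0} gives
\begin{equation}\label{small}
|U_m^j|\le C\delta^{\gamma_0}e^{-\beta_0(m-j)}\,,
\end{equation}
for some $\gamma_0\in(0,1)$. Choose $N=O(\log(K/\delta))$ so that every interval with $T\ge N$ has length at most $\delta/K$. Then
\begin{equation}\label{nest}
W\subset V_m^0\ \text{ if } m\le n-N\,,\qquad U_{m'}^0\subset V_m^0\ \text{ if } m'\ge m+N\,.
\end{equation}
If $m\le n-N$ and $U_m^j$ meets $\Crit$, then $R_j\le|U_m^j|\le Ce^{-\beta_0(m-j)}$. For a given $j$, this happens for at most $\beta_0^{-1}\log(C/R_j)$ values of $m>j$. By \eqref{rec}, the criticalities of the chains with $m\le n-N$ add up to at most $Dn/2$, where $D$ does not depend on $W$, $K$ or $\delta$. So we can find times $m_1<\dots<m_p\le n-N$, with gaps at least $N$ and $p\ge n/(2N)-1$, whose chains have criticality at most $D$.

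\smallskip
\emph{Step 3.} Take $K=4\sigma_D+3$ and $\beta=(\log2)/(2N)$, with $\delta$ fixed below. Take $t_0$ so small that $|h_t-\id|\le\delta/K$. Then $V_m^m$ is $\sigma_D$-inside $U_m^m$. We prove by induction on $n=T(W)$ that
$$|W|_t\le C_1e^{-\beta n}\,,\qquad C_1=2\sup_t|I_t|\,.$$
This is trivial if $n\le2N$. Otherwise, let $m\le n-N$. For $1\le j\le m$ we have $m-j\le T(U_m^j)\le T(f^jW)<n$, so that $|U_m^j|_t\le C_1e^{-\beta(m-j)}$ by induction. For all $j$ we have $|U_m^j|_t\le C\delta^{\gamma_0}$, by \eqref{small}. Therefore
$$\sum_j|U_m^j|_t\le C\delta^{\gamma_0}\beta^{-1}\log(1/\delta)\le C\delta^{\gamma_0}\log^2(K/\delta)\,.$$
The constant does not depend on $\delta$, and we fix $\delta$ so small that the smallness assumptions of Step~1 hold. Step~1 at the times $m_i$, together with \eqref{nest}, gives $|W|_t\le2^{-p}|I_t|\le C_1e^{-\beta n}$.
\end{proof}

We next prove Lemma~\ref{return}.

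\begin{proof}
Let $B$ be the ball of radius $\sigma^{1/2}$ centred at $c(t)$. Then $|f_tB|\le C\sigma$. If $\Lambda^n\le\sigma^{-1/4}$, the set $f_t^nB$ has length at most $C\sigma^{3/4}$ and contains $f_t^n(y)$. Thus $f_t^nB\subset B$, which contradicts exactness.
\end{proof}

Finally, we prove Lemma~\ref{cont}.

\begin{proof}
Put $L=\log(1/|W|_t)$ and fix a small $a>0$. We may assume that $L$ is large, since otherwise $T(J)$ is bounded. Let $n$ be the first time such that $|f^nW|_t\ge e^{-aL}$. Then $n\le T(W)\le CL$.

By Lemma~\ref{return}, the number of $j<n$ for which $h_tf^jW$ comes within $e^{-aL/2}$ of a critical point is bounded by some $D=D(a)$. At these times we use \eqref{remez}. At the other times, the distortion of $f_t$ on $h_tf^jW$ is at most $\exp(Ce^{-aL/2})$. Taking $\eta=a\ell^{-D}/2$, we get
$$\log\frac{|f^nW|_t}{|f^nJ|_t}\le\ell^D(\eta L+CD+1)\le aL\,.$$
So $|f^nJ|_t\ge e^{-2aL}$, and \eqref{esc} gives $T(J)\le n+2aL/\beta+C$. Since $L\le T(W)\log\Lambda+C$, it suffices to take $a$ small enough.
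\end{proof}

\section{The dependence of the conjugacy on the parameter}\label{three}

Let $\WW$ be the set of intervals with endpoints in $E$. If $W\in\WW$, then $fW\in\WW$, and
$$\lambda_W(t)=\log|W|_t$$
is a $C^r$ function of $t$.

\begin{proposition}\label{motion}
For every integer $1\le k\le r$ and every $\varepsilon>0$ there is $C$ such that, for all $t$, all $x\in E$ and all $W\in\WW$,
$$|\partial_t^kh_t(x)|\le C\,,\qquad|\lambda_W^{(k)}(t)|\le Ce^{\varepsilon T(W)}\,.$$
\end{proposition}

\begin{remark}
It follows from the proposition and \eqref{esc} that $\alpha=\partial_th_t|_{t=0}$ extends to a function on $I$ which is H\"older of every exponent smaller than $1$. It solves the twisted cohomological equation $\partial_tf_t|_{t=0}=\alpha\circ f-f'\alpha$. In \cite{BS3}, a continuous solution is constructed for horizontal vector fields under a Benedicks--Carleson condition.
\end{remark}

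\begin{proof}[Proof of Proposition \ref{motion}]
We use induction on $k$, so we assume the statement for the orders $1,\dots,k-1$ and all $\varepsilon$. Put $\kappa=\beta/(72q\log\Lambda)$. Choose $\eta'>0$ with $(1+\eta')^q\le1+\kappa/2$, and let $\eta$ and $C_0$ be given by Lemma~\ref{cont}. We may assume that $\varepsilon\le\beta\eta/6$.

To work with quantities which are known to be finite, we use difference quotients. Fix $t\ne t'$ and write
$$\Delta F=\frac{F^{(k-1)}(t)-F^{(k-1)}(t')}{t-t'}\,.$$
Let $\Delta h(x)$ be this quotient for the function $s\mapsto h_s(x)$. Let $\JJ\subset\WW$ consist of the intervals with an endpoint in $\Crit$, and set
$$M=\sup_{x\in E}|\Delta h(x)|\,,\qquad N=\sup_{J\in\JJ}e^{-\varepsilon T(J)}|\Delta\lambda_J|\,,\qquad Q=1+M+N\,.$$
Then $Q$ is finite, by \eqref{esc} if $k=1$ and by induction if $k\ge2$. We shall bound $Q$ independently of $t$ and $t'$.

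Let $W=[x,y]\in\WW$. Apply the chain rule to $|W|_s=e^{\lambda_W(s)}$, and use \eqref{esc} and the induction hypothesis for the terms of lower order. We get
\begin{align}
|\Delta\lambda_W|&\le C(T_1)(1+M)\qquad\text{if }T(W)\le T_1\,,\label{large}\\
|\Delta h(x)-\Delta h(y)|&\le Ce^{-\beta T(W)}\bigl(|\Delta\lambda_W|+e^{\varepsilon T(W)}\bigr)\,.\label{exp}
\end{align}

\smallskip
\emph{Step 1: one iterate.} Fix $\delta_1>0$, small compared with $|I|$ and with the distances between critical points. Let $W\in\WW$ have endpoints $y_1,y_2$ and length less than $\delta_1$. Let $c$ be a critical point nearest to $W$, and let $\widehat W$ be the convex hull of $W\cup\{c\}$. We call the intervals $J_i=[c,y_i]\subset\widehat W$ the \emph{legs} of $W$, omitting $J_i$ if $y_i=c$. Put $a_i=h_s(y_i)-c(s)$. The sign of $a_i$ does not depend on $s$, and $\log|a_i|=\lambda_{J_i}(s)$. We can write
$$\lambda_{fW}(s)-\lambda_W(s)=G\bigl(s,\lambda_{J_1}(s),\lambda_{J_2}(s)\bigr)\,.$$
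If $f$ is monotone on $W$, then
$$G=\log\Bigl|\int_0^1f_s'\bigl(c(s)+a_1+u(a_2-a_1)\bigr)\,du\Bigr|\,.$$
Otherwise $fW=fJ_2$, say, and
$$G=\log\Bigl|\int_0^1f_s'(c(s)+ua_2)\,du\Bigr|+\log\frac{|a_2|}{|a_1|+|a_2|}\,,\qquad|a_1|\le C|a_2|\,.$$
Put $R=\max|a_i|$, which is comparable to $|\widehat W|_s$. In the relevant range, $f_s'(c(s)+y)$ is $y^{\ell_c-1}$ times a nonvanishing $C^r$ function of $(s,y)$. So both integrals are comparable to $R^{\ell_c-1}$, and each derivative in $a_1$ or $a_2$ costs a factor $O(1/R)$. Hence, in the variables $(s,\log|a_1|,\log|a_2|)$, the partial derivatives of $G$ of orders $1$ to $k$ are bounded, and those which involve $\log|a_i|$ are $O(|a_i|/R)$.

Let $p_i=\max_{s\in\{t,t'\}}|J_i|_s/|\widehat W|_s$. We claim that
\begin{equation}\label{one}
|\Delta(\lambda_{fW}-\lambda_W)|\le C\Bigl(e^{\varepsilon T(\widehat W)/2}+\sum_ip_i|\Delta\lambda_{J_i}|\Bigr)\,.
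\end{equation}
For $k=1$, apply the mean value theorem on the segment joining the two values of $(s,\log|a_1|,\log|a_2|)$. The ratios $|a_i|/R$ are monotone along this segment, and \eqref{one} follows.

For $k\ge2$, the $(k-1)$th derivative of $\lambda_{fW}-\lambda_W$ is $\sum_iG_i\lambda_{J_i}^{(k-1)}+H$. Here $G_i$ is the derivative of $G$ in $\log|a_i|$, and $H$ only involves derivatives of the $\lambda_{J_i}$ of order at most $k-2$. The difference quotient of this expression is $\sum_iG_i(t)\Delta\lambda_{J_i}$, plus averages over $s\in[t,t']$ of $H'(s)$ and of $\frac{d}{ds}G_i(s)\,\lambda_{J_i}^{(k-1)}(t')$. By induction and \eqref{esc}, for any $\varepsilon'\in(0,1)$ these last terms are bounded by
$$C+C\max_i\frac{|J_i|_s}{|\widehat W|_s}\,|J_i|_s^{-\varepsilon'}\le C|\widehat W|_s^{-\varepsilon'}\,.$$
If $\varepsilon'$ is small, this is at most $Ce^{\varepsilon T(\widehat W)/2}$, and \eqref{one} is proved.

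Call a leg $J_i$ \emph{long} if $T(J_i)\le(1+\eta')T(\widehat W)+C_0$. If $J_i$ is not long, Lemma~\ref{cont} gives $|J_i|_s<|\widehat W|_s^{1+\eta}$ for all $s$. Then $p_i\le Ce^{-\beta\eta T(J_i)/2}$, and so $p_i|\Delta\lambda_{J_i}|\le CN$. Thus
\begin{equation}\label{one'}
|\Delta(\lambda_{fW}-\lambda_W)|\le C\Bigl(Qe^{\varepsilon T(\widehat W)/2}+\max_{J_i\text{ long}}|\Delta\lambda_{J_i}|\Bigr)\,.
\end{equation}

\smallskip
\emph{Step 2: a bound for $M$.} Let $W\in\WW$. Sum \eqref{one'} along the orbit of $W$ until the length reaches $\delta_1$, and then use \eqref{large}. There are at most $T(W)$ steps, and each long leg has $T\le2T(W)+C_0$. Therefore
\begin{equation}\label{all}
|\Delta\lambda_W|\le CQe^{3\varepsilon T(W)}\,.
\end{equation}
Given $T_0$, choose a finite set $E_0\subset E$ such that every other point of $E$ is joined to $E_0$ by an interval with $T\ge T_0$. On $E_0$, the quotient $\Delta h$ is bounded independently of $t$ and $t'$. By \eqref{exp} and \eqref{all},
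\begin{equation}\label{M}
M\le C(T_0)+C_2e^{-\beta T_0/2}Q\,,
\end{equation}
where $C_2$ does not depend on $T_0$.

\smallskip
\emph{Step 3: a bound for $N$.} Let $J=[c,x]\in\JJ$, with $T(J)$ large. Then
$$\lambda_{fJ}(s)=\ell_c\lambda_J(s)+\Phi(s,h_s(x))\,,$$
where $\Phi$ is a $C^r$ function which depends only on $c$. The last term contributes $O(1+M)$ to $\Delta$. Now sum \eqref{one'} along the orbit of $fJ$, as in Step~2. Call the long legs of the intervals $f^jJ$, $j\ge1$, which appear in this sum the \emph{successors} of $J$. We obtain
\begin{equation}\label{succ}
|\Delta\lambda_J|\le C\,T(J)\Bigl(Qe^{\varepsilon T(J)/2}+\max_{J'\text{ successor of }J}|\Delta\lambda_{J'}|\Bigr)\,.
\end{equation}
Let $J'=[c',y]$ be a successor arising at time $j$. The hull of $f^jJ\cup\{c'\}$ has $T\le T(J)-j$, and it contains $f^j(c)$ and $c'$. Since $J'$ is long, it follows that
\begin{equation}\label{succ'}
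T(J')\le(1+\eta')(T(J)-j)+C_0\,,\qquad|f^j(c)-c'|\le Ce^{-\beta T(J')/2}\,.
\end{equation}

Let $J^0=J,J^1,\dots,J^q$ be such that each $J^i$ is a successor of $J^{i-1}$, arising at time $j_i$, and put $T=T(J)$. If $T$ is large, then $T(J^i)\le(1+\kappa)T$ for all $i$. We claim that $T(J^i)\le(1-\kappa)T$ for some $i$.

Suppose not. The first inequality in \eqref{succ'} then gives $j_i\le3\kappa T$ for all $i$. Two of the $q+1$ intervals have the same critical endpoint $c_*$. Adding the times between them, and using the second inequality in \eqref{succ'}, we find $1\le j\le3q\kappa T$ with
$$|f^j(c_*)-c_*|\le C\Lambda^{3q\kappa T}e^{-\beta T/3}\le e^{-\beta T/4}\,.$$
Lemma~\ref{return} gives $j\ge\beta T/(16\log\Lambda)$. This is impossible, since $3q\kappa=\beta/(24\log\Lambda)$, and the claim is proved.

We may therefore iterate \eqref{succ} at most $q$ times, stopping at each interval $J'$ with $T(J')\le(1-\kappa)T$. For such an interval, $|\Delta\lambda_{J'}|\le Ne^{\varepsilon(1-\kappa)T}$. Since $(1+\kappa)/2\le1-\kappa$, we get
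$$|\Delta\lambda_J|\le(CT)^qQe^{\varepsilon(1-\kappa)T}\,.$$
So there is $T_1$ such that $e^{-\varepsilon T(J)}|\Delta\lambda_J|\le Q/4$ whenever $T(J)\ge T_1$. For the other $J\in\JJ$ we use \eqref{large}. Hence
$$N\le Q/4+C(T_1)(1+M)\,.$$

Finally, choose $T_0$ in \eqref{M} with $(1+C(T_1))C_2e^{-\beta T_0/2}\le1/4$. Then $Q\le C+Q/2$, so that $Q\le2C$. Letting $t'\to t$ in the definition of $M$ and in \eqref{all}, we obtain the proposition with $3\varepsilon$ in place of $\varepsilon$.
\end{proof}

\section{Uniform convergence to the SRB measure}\label{four}

Let $\LL_t$ be the Perron--Frobenius operator of $f_t$, and let $|\cdot|_1$ be the $L^1$ norm. From now on, $\gamma=\beta/(2\log\Lambda)<1/2$.

\begin{proposition}\label{mix}
If $t_0$ is small, there are $C$, $\theta<1$ and $f_t$-invariant probability densities $\rho_t$ such that, for every Lipschitz function $\psi$ on $I_t$,
$$\Bigl|\LL_t^n\psi-\rho_t\int\psi\,dx\Bigr|_1\le C\theta^n\|\psi\|_{\mathrm{Lip}}\,,\qquad\forall n\ge0\,.$$
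\end{proposition}

For a single map, exponential mixing is known \cite{PRL,RL}. We need uniform constants, so we give a proof. The counting in Step~1 goes back to Hofbauer \cite{Ho}. Steps 3 and 4 are a variant of the coupling arguments of \cite{Yo,KKM}.

\begin{proof}
We discard the countable sets of points which hit a critical point or a partition point. A \emph{lap} of $f^n$ is a maximal interval whose interior contains no critical point of $f^n$. Let $Z_n(x)$ be the lap which contains $x$. Clearly $T(Z_n(x))\ge n$, so that $|Z_n(x)|_t\le Ce^{-\beta n}$.

\smallskip
\emph{Step 1: counting laps.} Say that $m$ is \emph{bad} for $x$ if $f^mx$ is within $2\delta$ of an endpoint of $f^mZ_m(x)$. We claim that if $\delta$ is small then, for every $N_0\ge1$ and $n\ge N_0$, the points for which all $m\in[N_0,n]$ are bad lie in at most $C(N_0)e^{\beta n/2}$ laps of $f^n$.

If $m$ is bad, there is an endpoint $z$ of $Z_m(x)$ with $|f^m[x,z]|\le2\delta$. Either $z\in\partial I$, which leaves two possibilities for $Z_m(x)$, or $f^kz=c\in\Crit$ for some $k<m$. In the second case, $Z_{m-k}(f^kx)$ is one of the two laps of $f^{m-k}$ adjacent to $c$. Also $|f^kx-c|\le C\delta^{\gamma}$, by \eqref{esc}.

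Start with $m=n$ and repeat with $m=k$, until $k<N_0$ or the first case occurs. This gives times $n>k_1>\dots>k_p\ge0$. The lap $Z_n(x)$ is determined by these times, by one of $2q$ choices at each of them, and by one of $C(N_0)$ choices for the initial piece of orbit. By Lemma~\ref{return}, $p\le q(1+n/L)$, where $L\to\infty$ as $\delta\to0$. Summing $\binom np(2q)^p$ over these $p$ proves the claim. We fix such a $\delta<1/2$.

\smallskip
\emph{Step 2: an induced map.} Let $F$ be the preimage of a fixed point of $f$ under a high iterate. Then $fF\subset F$, and we may assume that the set $\PP$ of components of $I\setminus F$ has mesh at most $\delta$. Let $P(y)$ be the component containing $y$.

Let $\tau(x)$ be the least $m\ge N_0$ such that $f^mZ_m(x)$ contains the $\delta$-neighbourhood in $\real$ of $P(f^mx)$. Let $\omega(x)$ be the part of $Z_{\tau(x)}(x)$ which $f^{\tau(x)}$ maps onto $P(f^{\tau(x)}x)$. Since $fF\subset F$, both $Z_m(y)$ and $P(f^my)$ are constant on $\omega(x)$ for $m\le\tau(x)$. So the intervals $\omega$ are pairwise disjoint or equal, each lies in an element of $\PP$, and $\tau$ is constant on each. If $\tau(x)>n$, then all $m\in[N_0,n]$ are bad. By Step~1,
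\begin{equation}\label{tail}
\mathrm{Leb}\bigl(h_t\{\tau>n\}\bigr)\le C(N_0)e^{-\beta n/2}\,.
\end{equation}

Take $t_0$ so small that $|h_t-\id|\le\delta/4$. Let $x,y\in h_t\omega$ and $d=|f_t^\tau x-f_t^\tau y|$. Apply Lemma~\ref{koebe} to the interval $U$ for which $f_t^\tau h_tU$ is the $(\delta\sqrt d/2)$-neighbourhood of $[f_t^\tau x,f_t^\tau y]$. By \eqref{esc}, $|f^jU|_t\le Ce^{-\beta(\tau-j)}d^\gamma$. Hence
\begin{equation}\label{dist}
\Bigl|\log\frac{(f_t^\tau)'(x)}{(f_t^\tau)'(y)}\Bigr|\le Ad^\gamma\,,\qquad|x-y|\le Ce^{-\beta N_0}d\,,
\end{equation}
where $A$ and $C$ do not depend on $N_0$.

Let $\KK$ be the set of probability densities $g$ which are supported on a single $h_tP$, $P\in\PP$, and satisfy $|\log g(x)-\log g(y)|\le2A|x-y|^\gamma$ there. Let $\KK'$ be the set of nonnegative functions which, on each $h_t\omega$, either vanish or satisfy this inequality with $4A$ in place of $2A$. If $N_0$ is large, \eqref{dist} shows that
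\begin{equation}\label{cone}
\LL_t^{\tau(\omega)}(g1_{h_t\omega})\ \text{ is a multiple of an element of }\KK\,,\qquad\forall g\in\KK'\,.
\end{equation}

\smallskip
\emph{Step 3: regeneration.} Choose $N_1$ with $f^{N_1}P=I$ for all $P\in\PP$. Choose $m_*$ and a component $J_*$ of $I\setminus f^{-m_*}F$ whose closure avoids $f^j(\Crit\cup\partial I)$ for $0\le j\le N_1+1$. Now fix $N_0\ge m_*+N_1+1$ so that \eqref{cone} holds. Let $e_*$ be the uniform probability density on $h_tJ_*$.

For $P\in\PP$ and $n\in\{N_1,N_1+1\}$, some interval $J_{P,n}\subset P$ is mapped diffeomorphically onto $J_*$ by $f^n$. Both $J_*$ and $J_{P,n}$ are unions of intervals $\omega$, up to null sets. Let $b_{P,n}$ be equal to $|(f_t^n)'|/|J_*|_t$ on $h_tJ_{P,n}$, and to zero elsewhere. Then $\LL_t^nb_{P,n}=e_*$, and $b_{P,n}$ is uniformly bounded and Lipschitz on its support.

The elements of $\KK$ are uniformly bounded above and below on their supports. So there is $a>0$ such that each $g\in\KK$, supported on $h_tP$ say, can be written as
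$$g=a\,b_{P,N_1}+a\,b_{P,N_1+1}+\tilde g\,,\qquad\tilde g\in\KK'\,,\quad\int\tilde g\,dx=1-2a\,.$$
By \eqref{tail}, there is $\varepsilon>0$, independent of $g$ and $t$, with
$$\sum_\omega e^{\varepsilon\tau(\omega)}\int_{h_t\omega}\tilde g\,dx\le1-a\,.$$
By \eqref{cone}, we can decompose each $\LL_t^{\tau(\omega)}(\tilde g1_{h_t\omega})$ in the same way, and pull the pieces back to $h_t\omega$. Repeating this indefinitely, and grouping the pieces by the time at which they become multiples of $e_*$, we obtain
\begin{equation}\label{regen}
g=\sum_{n\ge1}g_n\,,\qquad g_n\ge0\,,\qquad\LL_t^ng_n=p_ne_*\,,\qquad\sum_np_n=1\,,\qquad\sum_np_ne^{\varepsilon n}\le C\,,
\end{equation}
with $p_{N_1},p_{N_1+1}\ge a$.

Since $e_*\in\KK'$, one application of \eqref{cone} gives a decomposition \eqref{regen} for $g=e_*$ as well. Looking at one fixed $\omega\subset J_*$, we see that it satisfies $p_{n_0},p_{n_0+1}\ge a'$, where $n_0$ and $a'>0$ do not depend on $t$.

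\smallskip
\emph{Step 4: renewal.} Put $u_n=\LL_t^ne_*$. By \eqref{regen} for $e_*$,
$$u_n=\sum_{j=1}^np_ju_{n-j}+v_n\,,\qquad|v_n|_1\le Ce^{-\varepsilon n}\,.$$
Therefore, for $|z|<1$,
$$(1-z)\sum_nu_nz^n=\frac1{D(z)}\sum_nv_nz^n\,,\qquad D(z)=\frac{1-\sum_np_nz^n}{1-z}\,.$$
The function $D$ is holomorphic for $|z|<e^\varepsilon$. It has no zero in the closed unit disc, because $D(1)\ge1$ and two consecutive $p_n$ are positive. The sequences $(p_n)$ which satisfy the conditions above form a compact set. So $|D|$ is uniformly bounded below on a disc of radius larger than $1$, and Cauchy's inequality gives $|u_{n+1}-u_n|_1\le C\theta^n$.

Let $\rho_t=\lim u_n$. For $g\in\KK$, \eqref{regen} gives $\LL_t^ng=\sum_{j\le n}p_ju_{n-j}+O(e^{-\varepsilon n})$ in $L^1$, and this tends to $\rho_t$ at a uniform exponential rate. Finally, on each $h_tP$ a Lipschitz function $\psi$ is a linear combination of two elements of $\KK$, with coefficients $O(\|\psi\|_{\mathrm{Lip}})$.
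\end{proof}

\section{The susceptibility function in the smooth case}\label{five}

We now prove Theorem~\ref{main}. By Proposition~\ref{mix} and density, $\LL_t^ng\to\rho_t\int g\,dx$ for all $g\in L^1$. So $\mu_t=\rho_t\,dx$ is the only absolutely continuous invariant probability measure, and it is mixing. The complement of its basin is invariant and $\mu_t$-null, hence Lebesgue-null. Also, $\RR_n\to\RR$ pointwise.

We may assume that $r=k+1$. Let $m_t$ be the image of $\psi\,dx$ under $h_t^{-1}$. For $B$ in the H\"older space $C^\gamma(I)$, put
$$\nu_{n,t}(B)=\int B\circ f^n\,dm_t\,.$$
Then
\begin{equation}\label{pull}
\RR_n(t)=\nu_{n,t}(\varphi\circ h_t)\,,
\end{equation}
and Proposition~\ref{mix} gives
\begin{equation}\label{C0}
|\nu_{n+1,t}(B)-\nu_{n,t}(B)|\le C\theta^n\sup|B|\,.
\end{equation}

\begin{lemma}\label{subexp}
For every $\varepsilon>0$ there is $C$ such that, for all $n$ and all $B\in C^\gamma(I)$, the function $t\mapsto\nu_{n,t}(B)$ is $C^r$, with $C^r$ norm at most $Ce^{\varepsilon n}\|B\|_{C^\gamma}$.
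\end{lemma}

\begin{proof}
Since $E$ is dense, there are nested partitions $\QQ_i$ of $I$ into intervals of $\WW$ with lengths comparable to $2^{-i}$. By \eqref{esc0}, $T(W)\le C(1+i)$ for $W\in\QQ_i$. If $x_W$ is the left endpoint of $W$, then
$$m_t(W)=|W|_t\int_0^1\psi\bigl(h_t(x_W)+u|W|_t\bigr)\,du\,.$$
We have $\sum_{W\in\QQ_i}|W|_t=|I_t|$. So Proposition~\ref{motion} gives, for any $\varepsilon'\in(0,\gamma)$,
$$\sum_{W\in\QQ_i}|\partial_t^jm_t(W)|\le C2^{\varepsilon'i}\,,\qquad0\le j\le r\,.$$
The Riemann sums $S_i(t)=\sum_{W\in\QQ_i}B(f^nx_W)\,m_t(W)$ converge to $\nu_{n,t}(B)$. Since $\|B\circ f^n\|_{C^\gamma}\le\Lambda^{\gamma n}\|B\|_{C^\gamma}$, they satisfy
$$\|S_i\|_{C^r}\le C2^{\varepsilon'i}\|B\|_{C^\gamma}\,,\qquad\|S_{i+1}-S_i\|_{C^r}\le C\Lambda^{\gamma n}2^{(\varepsilon'-\gamma)i}\|B\|_{C^\gamma}\,.$$
Use the first bound for the least $i$ with $2^i\ge\Lambda^n$, and sum the second from there on. The result is $C\Lambda^{\varepsilon'n}\|B\|_{C^\gamma}$.
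\end{proof}

On a compact interval we have the Landau--Kolmogorov inequality
$$\|F\|_{C^k}\le C\|F\|_{C^0}^{1/r}\|F\|_{C^r}^{1-1/r}\,.$$
Apply it to $F(t)=\nu_{n+1,t}(B)-\nu_{n,t}(B)$, using \eqref{C0} and Lemma~\ref{subexp} with a small $\varepsilon$. We find $\theta_1\in[\theta,1)$ such that
\begin{equation}\label{Ck}
\bigl|\partial_t^i(\nu_{n+1,t}-\nu_{n,t})(B)\bigr|\le C\theta_1^n\|B\|_{C^\gamma}\,,\qquad0\le i\le k\,.
\end{equation}

Next, for $W=[x,y]\in\WW$ and $j\le r$, Proposition~\ref{motion} and \eqref{esc} give
$$|\partial_t^j(h_t(x)-h_t(y))|\le Ce^{-\beta T(W)/2}\le C|x-y|^\gamma\,.$$
Since $E$ is dense, Taylor's formula shows that $t\mapsto h_t$ is a $C^k$ map into $C^\gamma(I)$. In the same way, by Lemma~\ref{subexp}, $t\mapsto\nu_{n,t}$ is a $C^k$ map into the dual of $C^\gamma(I)$. If $\varphi$ is $C^\infty$, we may thus differentiate \eqref{pull}. For $j\le k$,
$$(\RR_{n+1}-\RR_n)^{(j)}(t)=\sum_{i=0}^j\binom ji\bigl(\partial_t^i(\nu_{n+1,t}-\nu_{n,t})\bigr)\bigl(\partial_t^{j-i}(\varphi\circ h_t)\bigr)\,.$$
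For $i=0$, use \eqref{C0} and $\sup|\partial_t^j(\varphi\circ h_t)|\le C\|\varphi\|_{C^k}$. For $i\ge1$, use \eqref{Ck} and $\|\partial_t^{j-i}(\varphi\circ h_t)\|_{C^\gamma}\le C\|\varphi\|_{C^k}$. We obtain
$$\|\RR_{n+1}-\RR_n\|_{C^k}\le C\theta_1^n\|\varphi\|_{C^k}\,.$$
For fixed $n$, the map $\varphi\mapsto\RR_n$ is continuous in the $C^k$ norms, so this bound extends to all $C^k$ functions $\varphi$. Hence $\RR_n$ converges exponentially fast in $C^k$, and its limit is $\RR$.

Finally, if $\partial_tf_t|_{t=0}=X\circ f$, the chain rule gives
$$\partial_t\varphi(f_t^nx)|_{t=0}=\sum_{j=0}^{n-1}\bigl(X\cdot(\varphi\circ f^j)'\bigr)(f^{n-j}x)\,.$$
Integrating against $\psi$, we get $\RR_n'(0)=\Psi^{[n]}$. This ends the proof of Theorem~\ref{main}.\qed

\section{The susceptibility function in the piecewise expanding case}\label{six}

In this section, $f$ and $X$ are as in \cite[Section 2]{Ba}. The map $f$ is continuous and unimodal, with two expanding $C^3$ branches. Its critical point $c$ is not periodic, and $f$ is mixing on $[c_2,c_1]$, where $c_k=f^k(c)$. The function $X$ is $C^2$, and $X'$ has bounded variation.

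We use two facts from \cite[Lemma 2.1, Proposition 3.3 and its proof]{Ba}. First, $\LL$ has a spectral gap on the space $BV$ of functions of bounded variation. Second, let $\psi$ be a $C^2$ probability density supported in $(c_2,c_1)$, and put $\psi_m=\LL^m\psi$. Then the densities $\chi_m$ of the absolutely continuous parts of the measures $\psi_m'$ are bounded in $BV$.

Let $\chi$ be the density of the absolutely continuous part of $\rho_0'$. Let $s_1$ be the jump of $\rho_0$ at $c_1$, and put $s_k=s_1/(f^{k-1})'(c_1)$. The vanishing of the weighted total jump of \cite{Ba} reads
\begin{equation}\label{hor}
\sum_{k\ge1}\frac{X(c_k)}{(f^{k-1})'(c_1)}=0\,.
\end{equation}
Adding a constant to $\varphi$ changes neither $\RR'(0)$ nor $\Psi^{[n]}$, so we assume that $\int\varphi\,d\mu_0=0$. The number introduced in \cite[Proposition 4.4]{Ba} is then
$$\Psi_1=-\sum_{i\ge1}\varphi(c_i)\sum_{k=1}^is_kX(c_k)-\sum_{j\ge0}\int(\varphi\circ f^j)\,(X'\rho_0+X\chi)\,dx\,.$$
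If the family $f_t$ stays in the topological class of $f$, then \eqref{hor} holds and $\RR'(0)=\Psi_1$, by \cite{BS1}. The next proposition therefore gives $\RR'(0)=\lim_n\Psi^{[n]}$ in this case too.

\begin{proposition}\label{pw}
If \eqref{hor} holds and $\varphi$ is $C^1$, then $\Psi^{[n]}\to\Psi_1$.
\end{proposition}

\begin{proof}
Let $a_m$ be the jump of $\psi_m$ at $c_1$. Since $\psi_m\to\rho_0$ in $BV$, we have $a_m\to s_1$, and $\chi_m\to\chi$ in $L^1$. The operator $\LL$ creates a jump at $c_1$, and it carries a jump at $x\ne c$ to $f(x)$, dividing it by $f'(x)$. As $c$ is not periodic, the atomic part of $\psi_m'$ is
$$\sum_{k=1}^m\frac{a_{m-k+1}}{(f^{k-1})'(c_1)}\,\delta_{c_k}\,.$$
Integrate each term of \eqref{sum} by parts, and group the atoms according to $i=j+k$. This gives
\begin{align*}
\Psi^{[n]}={}&-\sum_{i=1}^na_{n-i+1}\,\varphi(c_i)\sum_{k=1}^i\frac{X(c_k)}{(f^{k-1})'(c_1)}\\
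&-\sum_{j=0}^{n-1}\int(\varphi\circ f^j)\,(X'\psi_{n-j}+X\chi_{n-j})\,dx\,.
\end{align*}
By \eqref{hor}, the inner sum on the first line is exponentially small in $i$. The functions $X'\psi_m+X\chi_m$ are bounded in $BV$ and $\int\varphi\,d\mu_0=0$, so the integrals on the second line are exponentially small in $j$, uniformly in $n$. We conclude by dominated convergence.
\end{proof}

\end{document}
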